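# Bounding Non-Invertible Symmetry Fractionalization in (2+1)d Topological Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study gaugings of (2+1)d topological orders whose algebra of surfaces has two indecomposable summands, $S_1\boxplus S$. When the anyons have integer quantum dimensions, we bound the size of the gauged theory explicitly, provided that $S$ is non-invertible or its crosscap amplitude is non-zero. In particular, every Abelian or Dijkgraaf–Witten theory of odd order has only finitely many two-surface gaugings. The same bound shows that, for every finite group $G$, the near-group fusion rules $G+m$ are realized for only finitely many $m$. Our main tools are analogues, for modular data, of Frobenius' theorem and of Brauer's block orthogonality.

## 1. Introduction

Balasubramanian, Buican, Delcamp and Radhakrishnan [1] describe the gauging of a non-invertible symmetry of a TQFT in terms of an algebra of condensation surfaces, $\widehat{\mathcal A}_S$ (see [2] for later developments). The lines bounding these surfaces form a fusion category. Its fusion ring is the *generalized symmetry fractionalization*, and its associator is the *generalized discrete torsion*.

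An invertible symmetry has finitely many fractionalization classes. In the non-invertible case, finiteness is obtained in [1] only by assuming rank finiteness for fusion categories, which is an open problem. The difficulty is already present for $\widehat{\mathcal A}_S\simeq S_1\boxplus S$, where $S_1$ is the trivial surface. For example, if the anyons form a group $G$ and $S$ has a single twisted sector line $\rho$, the possible fusion rules are the near-group rules $G+m$,

$$\rho\otimes\rho\cong\bigoplus_{g\in G}g\ \oplus\ m\cdot\rho\,. \tag{1.1}$$

Constraint 4.4 of [1] excludes them for non-invertible $S$ in certain Abelian gauge theories. It leaves $m$ unconstrained when the surface is, say, charge conjugation.

Whether $m$ is bounded for fixed $G$ is a long-standing question [3,6]. A bound is known for the trivial group and $\mathbb Z_2$ [4], for $\mathbb Z_3$ [5], for $\mathbb Z_2^k$ [6], for $\mathbb Z_4$ [7], and for a family of groups of square order and large 2-rank [8]. For general $G$, the strongest result we know is the conductor bound of [8,9], which confines $d_\rho$ to finitely many quadratic fields. Each field can still contain infinitely many candidates. For $G=\mathbb Z_5$ and $m=5k$, the Fibonacci numbers $k=8,144,2584,\dots$ pass both the conductor bound and the parity test of [8].

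In this paper we bound $m$ for every $G$, as a case of a more general result. A *two-sector category* is a pseudo-unitary fusion category $\mathcal A=\mathcal A_0\boxplus\mathcal A_1$ such that

- $\mathcal A_0$ is a fusion subcategory whose lines have integer dimensions, and
- $\mathcal A_1$ is an indecomposable left $\mathcal A_0$-module category.

With sums running over simple lines, we set

$$D=\sum_{a\in\mathcal A_0}d_a^2\,,\qquad d=\frac1D\sum_{x\in\mathcal A_1}d_x^2\,,\qquad \kappa=\sum_{x\in\mathcal A_1}\nu_2(x)\,d_x\,. \tag{1.2}$$

Here $\nu_2(x)$ is the Frobenius–Schur indicator, equal to $\pm1$ for self-dual $x$ and to $0$ otherwise. We call $\kappa$ the *crosscap amplitude*, since it is proportional to the contribution of $\mathcal A_1$ to the $\mathbb{RP}^3$ partition function. Our main result is

$$\kappa\neq0\quad\Longrightarrow\quad \log d\le 150\,D^7\,(2+\log D)\,. \tag{1.3}$$

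The hypothesis holds automatically if $D$ is odd or if $\mathcal A_1$ has a single simple line. We do not settle the general case $\kappa=0$.

The idea is to reduce modulo a prime. If $d$ is very large, then $d\equiv-1$ modulo some large prime, so the residue of $\kappa$ is a square root of a small negative integer. Unitarity of the modular data forces the same residue to be a fraction with small numerator and denominator. These two statements are incompatible.

The paper is organized as follows. In Sec. 2 we relate two-surface algebras to two-sector categories and treat non-invertible $S$. In Sec. 3 we prove two general theorems on modular data modulo a prime, and in Sec. 4 we use them to derive (1.3). Sec. 5 contains applications, and Sec. 6 lists open problems. App. A supplies an integrality argument.

## 2. Algebras built from two surfaces

### 2.1 Quantum dimensions in a two-sector category

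We begin with a computation that is familiar for near-group and related fusion rings [4,6]. In the complexified fusion ring of $\mathcal A$, put

$$e=\frac1D\sum_{a\in\mathcal A_0}d_a\,a\,,\qquad h=\frac1{Dd}\sum_{x\in\mathcal A_1}d_x\,x\,.$$

The Perron–Frobenius vector of the module $\mathcal A_1$ is unique up to scale, so $ex=d_xh$ for $x\in\mathcal A_1$. Taking duals gives $xe=d_xh$. Hence $e$ is a central idempotent, and the ideal it generates is spanned by $e$ and $h$.

Since $e+dh$ is proportional to the regular element, $h(e+dh)=e+dh$. Equivalently, $(h-e)(dh+e)=0$. Exactly two characters therefore send $e$ to $1$. One is the quantum dimension, and the other is

$$\dim'(a)=d_a\,,\qquad \dim'(x)=-d_x/d\,. \tag{2.1}$$

For an object $X$ of $\mathcal A$, write $d_X=\alpha_X+\beta_X$, where $\alpha_X$ and $\beta_X$ are the dimensions of its parts in $\mathcal A_0$ and $\mathcal A_1$. Note that $\alpha_X$ is a non-negative integer. By (2.1),

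$$d_X+d\,\dim'(X)=(1+d)\,\alpha_X\,. \tag{2.2}$$

Taking $X=x\otimes y^*$ with $x,y\in\mathcal A_1$ shows that $d_xd_y/d$ is a positive integer. The integers $d_x^2/d$ sum to $D$, and the non-self-dual lines come in pairs. It follows that

$$k:=\kappa^2/d\ \in\ \mathbb Z\,,\qquad 0\le k\le D^2\,,\qquad k\equiv D\pmod 2\,. \tag{2.3}$$

Suppose that every $d_x$ is rational. Then $d_x/d=-\dim'(x)$ is a positive rational algebraic integer, so $D\ge d_x^2/d\ge d$.

Suppose instead that some $d_x$ is irrational. Every Galois conjugate of the dimension character sends $e$ to $1$. The dimensions therefore generate a real quadratic field $K$, whose non-trivial automorphism $\sigma$ exchanges the two characters. We conclude:

**Claim 2.1:** *If $d>D$, then $K=\mathbb Q(d)$ is real quadratic, $\sigma(d_X)=\dim'(X)$ for all $X$, and $\sigma(d)=1/d$.*

### 2.2 The surface $S$

Let $\mathcal B$ be a unitary modular tensor category (MTC). A gaugeable algebra of surfaces is a unitary fusion category $\mathcal A$ with a braided functor $\mathcal B\to\mathcal Z(\mathcal A)$. The gauged theory $\mathcal B'$ is determined by $\mathcal Z(\mathcal A)\simeq\mathcal B\boxtimes\overline{\mathcal B'}$ [1]. Suppose that $\mathcal A\simeq S_1\boxplus S$ as a $\mathcal B$-module, with $S$ indecomposable.

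The functor $\mathcal B\to\mathcal A$ is then fully faithful. Otherwise some simple $a\neq1$ would have $\mathrm{Hom}_{\mathcal A}(a,1)\ne0$. This would give $\mathrm{Hom}(a\otimes x,x)\neq0$ for every simple $x$, which fails in the summand $S_1$. We may thus take $\mathcal A_0=\mathcal B$ and $\mathcal A_1=S$. If $\mathcal B$ has integer dimensions, $\mathcal A$ is a two-sector category.

Let $W_{aX}$ be the multiplicity of $a\in\mathcal B$ in the image of $X\in\mathcal B'$. We recall the following facts from [1].

- The surface $S_1\boxplus S$ acts on genuine lines by the symmetric matrix $WW^\dagger$, and $S(1)$ contains $1$ once.
- The dual condensable algebra is $A_L=\bigoplus_XW_{1X}X$. It has dimension $1+d$, and $\sum_XW_{aX}d_X=(1+d)d_a$.
- The number of twisted sector lines of $S$ is the trace of its action on genuine lines. This is the fixed point theorem.

Since $(WW^\dagger)_{11}=2$, we have $A_L=1\oplus b_L$ with $b_L$ simple of dimension $d$. By the sandwich decomposition [1,10], $S$ is invertible in $\mathsf{Mod}(\mathcal B)$ exactly when $S(1)=1$ on genuine lines. This happens exactly when $W_{ab_L}=0$ for all $a\neq1$.

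Suppose that $\mathcal B$ has integer dimensions and $d>D$. Claim 2.1 and (2.2) give $\alpha_{b_L}=1$, so $S$ is invertible.

Now let $\mathcal B$ be arbitrary, and suppose that $S$ has one twisted sector line. The fixed point theorem gives $(WW^\dagger)_{aa}=1$ for $a\ne1$. If $W_{ab_L}\neq0$, it is the only non-zero entry in its row and equals $1$. Then $d=(1+d)d_a$, which is impossible. To summarize:

**Constraint 2.2:** *Let $S_1\boxplus S$ be gaugeable, with $S$ non-invertible. Then $S$ has at least two twisted sector lines. If $\mathcal B$ has integer quantum dimensions, then also $d\le D$.*

The first statement extends Constraint 4.4 of [1] to every TQFT. The difficult case is that of an invertible surface whose twisted lines do not fuse according to a $\mathbb Z_2$ grading, so that the gauging is still non-invertible. For this case we need new tools.

## 3. Modular data modulo a prime

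### 3.1 Conventions and known results

In this section, $\mathcal C$ is the Drinfeld center of any pseudo-unitary fusion category. We identify its torus Hilbert space with its complexified fusion ring. The simple lines form an orthonormal basis, and $\mathbf 1$ is the vector of the trivial line.

Let $\mathsf S$ be the unitary S-matrix, let $\mathsf T=\mathrm{diag}(\theta_Z)$, and let $N$ be the order of $\mathsf T$. The characters of the fusion ring are $\chi_Z(V)=(\mathsf SV)_Z/\mathsf S_{1Z}$. Their values on simple lines are algebraic integers. With $\Lambda_V=\mathrm{diag}(\chi_Z(V))$, multiplication by $V$ is the matrix $\mathsf S^{-1}\Lambda_V\mathsf S$. We also put

$$\mathsf U=\mathsf S\mathsf T\mathsf S^{-1}=\mathsf S^{-1}\mathsf T\mathsf S=\mathsf T^{-1}\mathsf S^{-1}\mathsf T^{-1}. \tag{3.1}$$

We use three known results.

**(M1) Congruence property** [11]. The assignment $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\mapsto\mathsf S$, $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\mapsto\mathsf T$ defines a unitary representation $\varrho$ of $\Gamma=SL_2(\mathbb Z/N)$, with entries in $\mathbb Q(\zeta_N)$.

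**(M2) Galois symmetry** [12]. Let $\sigma_\ell$ send $\zeta_N$ to $\zeta_N^\ell$, and let $\bar\ell$ be the inverse of $\ell$ modulo $N$. Then $\sigma_\ell(\varrho(g))=\varrho(\delta g\delta^{-1})$ with $\delta=\mathrm{diag}(\ell,1)$. Moreover, $\mathsf G_\ell=\varrho(\mathrm{diag}(\ell,\bar\ell))$ is a signed permutation matrix, and

$$\sigma_\ell(\mathsf S)=\mathsf G_\ell\mathsf S=\mathsf S\mathsf G_\ell^{-1}=\mathsf T^\ell\mathsf S\mathsf T^{\bar\ell}\mathsf S\mathsf T^\ell\,. \tag{3.2}$$

The underlying permutation $Z\mapsto Z^\ell$ obeys $\chi_{Z^\ell}(X)=\sigma_\ell(\chi_Z(X))$ and $\theta_{Z^\ell}=\theta_Z^{\ell^2}$.

**(M3) Generalized indicators** [11]. For simple $X,Z,Z'$ and $n\ge1$, the entry $(\mathsf U^n\Lambda_X\mathsf U^{-n})_{ZZ'}$ is the trace of a rotation operator $E$ on $\mathrm{Hom}(Z\otimes Z'^*,X^{\otimes n})$, with $E^n=\theta_{Z'}/\theta_Z$. In particular, this entry is an algebraic integer.

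For a prime $p$, write $N=N_pN_{p'}$, where $N_p$ is the $p$-part of $N$. The Chinese remainder theorem gives $\Gamma=\Gamma_p\times\Gamma_{p'}$. We obtain commuting factorizations $\mathsf S=\mathsf S_p\mathsf S_{p'}$, and likewise for $\mathsf T$ and $\mathsf U$.

All these factors are symmetric matrices. Indeed, transposition corresponds to the anti-automorphism of $\Gamma$ that swaps the diagonal entries, and this respects the product decomposition. By (M2), $\varrho(\Gamma_p)$ has entries in $\mathbb Q(\zeta_{N_p})$, a field with a *unique* prime above $p$.

### 3.2 A Frobenius theorem

Fix a prime $\mathfrak p$ of $\mathbb Q(\zeta_N)$ above $p$, with uniformizer $\pi$. Let $R$ be the ring of linear combinations of simple lines with $\mathfrak p$-integral coefficients.

Choose a power $n>1$ of $p$ with $n\equiv0$ modulo $N_p$ and $n\equiv1$ modulo $N_{p'}$. Then $\mathsf T^n=\mathsf T_{p'}$ and $\mathsf U^n=\mathsf U_{p'}$. Consider the linear map

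$$\psi(V)=\mathsf S_{p'}^{-1}\Lambda_V\mathsf S_{p'}\mathbf 1=\mathsf T^n\,\mathsf U^n\Lambda_V\mathsf U^{-n}\,\mathbf 1\,,$$

where the second equality follows from (3.1).

For simple $X$, (M3) says that the $Z$-coefficient of $\psi(X)$ is the trace of $\theta_Z^nE$ on $\mathrm{Hom}(Z,X^{\otimes n})$. The scalar $(\theta_Z^nE)^n=\theta_Z^{n^2-1}$ has $p$-power order. Every eigenvalue of $\theta_Z^nE$ is therefore a root of unity of $p$-power order, and so is congruent to $1$ modulo any prime above $p$. Hence $\psi(X)\equiv X^n$ modulo $\pi R$.

The $n$-th power map is additive on $R/\pi R$, and it fixes the residue field $\mathbb F_p(\zeta_{N_{p'}})$. Thus

$$\psi(V)\equiv V^n \pmod{\pi R}\qquad\text{for all }V\in R\,. \tag{3.3}$$

Now define $\Theta$ by $\Lambda_\Theta=\mathsf T_{p'}$, so that multiplication by $\Theta$ is $\mathsf U_{p'}$. Then $\Theta^n=\Theta$ and $\psi(\Theta)=\mathsf U_{p'}\mathbf 1=\Theta$. Let $s\ge0$ be minimal with $V=\pi^s\Theta\in R$. If $s>0$, then (3.3) gives

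$$V=\psi(V)\equiv V^n=\pi^{s(n-1)}V\equiv0\pmod{\pi R}\,,$$

contradicting minimality. So $\Theta\in R$, and $\mathsf U_{p'}$ is $\mathfrak p$-integral. Since $\mathsf T_{p'}$ and $\mathsf U_{p'}$ generate the finite group $\varrho(\Gamma_{p'})$, we have proved:

**Frobenius theorem:** *Every matrix in $\varrho(\Gamma_{p'})$ is integral at all primes above $p$.*

For the untwisted gauge theory of a finite group $G$, the entry $(\mathsf U_{p'})_{11}$ is the fraction of elements of $p$-power order. Its $p$-integrality is a case of Frobenius' classical theorem. Congruences of the type (3.3) underlie the Cauchy theorems of [13], and related ones appear in [14]. The question of a Frobenius theorem for indicators was raised in [15].

### 3.3 Blocks

Fix a prime $\mathfrak q$ above $q$. Following Brauer, we say that $Y$ and $Z$ lie in the same *block* if $\chi_Y(X)\equiv\chi_Z(X)$ modulo $\mathfrak q$ for all simple $X$. The congruence then holds for every $\mathfrak q$-integral combination of lines. Applying it to $\Theta$, with $p=q$, shows that $\mathsf T_{q'}$ is constant on blocks, because roots of unity of order prime to $q$ are distinct modulo $\mathfrak q$.

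Let $P_B$ be the coordinate projection onto a block $B$. We first show that $P_B=\Lambda_V$ for a $\mathfrak q$-integral $V$. For $Y\in B$ and $Z\notin B$, pick $X$ with $\chi_Y(X)\not\equiv\chi_Z(X)$, and form

$$\frac{X-\chi_Z(X)\mathbf 1}{\chi_Y(X)-\chi_Z(X)}\,.$$

Let $f_Y$ be the product of these elements over all $Z\notin B$. Then $V=\mathbf 1-\prod_{Y\in B}(\mathbf 1-f_Y)$ has the required properties. In particular, $\mathsf S^{-1}P_B\mathsf S$ is $\mathfrak q$-integral.

Next consider

$$P'=\mathsf S_q^{-1}P_B\,\mathsf S_q=\mathsf S_{q'}\,(\mathsf S^{-1}P_B\mathsf S)\,\mathsf S_{q'}^{-1}\,.$$

By the Frobenius theorem, the first expression is integral at all primes not above $q$, and the second is integral at $\mathfrak q$. The entries lie in $\mathbb Q(\zeta_{N_q})$, which has only one prime above $q$. They are therefore algebraic integers.

Every Galois conjugate of $P'$ is an orthogonal projection. Each diagonal entry thus has all its conjugates in $[0,1]$, and must equal $0$ or $1$. An orthogonal projection with this property is diagonal, so $P'$ commutes with $\mathsf T_q$. Equivalently, $P_B$ commutes with $\mathsf U_q$. It also commutes with $\mathsf T_q$, and we obtain:

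**Block theorem:** *The span of each block is preserved by $\varrho(\Gamma_q)$. All twists in the block of the trivial line have $q$-power order.*

## 4. Bounding the fractionalization

Let $\mathcal A$ be a two-sector category with $\kappa\neq0$, and take $\mathcal C=\mathcal Z(\mathcal A)$. The bound (1.3) is trivial for $d\le D$, so we assume $d>D$ and use Claim 2.1. For $Z\in\mathcal C$, the numbers $\alpha_Z$ and $\beta_Z$ refer to the underlying object of $\mathcal A$.

### 4.1 The Galois partner of the trivial line

Let $\Delta$ be the discriminant of $K$. Let $\omega(\ell)=\pm1$ according to whether $\sigma_\ell$ fixes $K$ or not. This is a Dirichlet character of conductor $\Delta$.

The entries $\mathsf S_{1Z}=d_Z/(D(1+d))$ lie in $K$. By (3.2), there is a simple line $b$ with $\mathsf S_{bZ}=\sigma(\mathsf S_{1Z})$ for all $Z$. No sign appears, because $\sigma(\mathsf S_{11})=d\,\mathsf S_{11}$ is positive. It follows that $d_b=d$ and $\theta_b=1$, and that $\mathsf G_\ell$ fixes or swaps $\mathbf 1$ and $b$ according to $\omega(\ell)$. As in [9], we consider the vector

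$$v=\mathbf 1-b\,,\qquad \mathsf Tv=v\,,\qquad \mathsf G_\ell v=\omega(\ell)v\,.$$

The numbers $t_Z=\chi_Z(b)=\sigma(\mathsf S_{1Z})/\mathsf S_{1Z}$ are algebraic integers of $K$ of norm one. In particular, $d=t_1$ is a unit. We write $d=\epsilon^j$, where $\epsilon>1$ generates the positive units of norm one.

By (2.2),

$$(\mathsf S(\mathbf 1+b))_Z=\mathsf S_{1Z}(1+t_Z)=\frac{\alpha_Z}{D}\,,\qquad\text{so}\qquad \sum_Z\alpha_Z^2=2D^2\,. \tag{4.1}$$

We call $Z$ *confined* if $\alpha_Z=0$, in which case $t_Z=-1$. There are at most $2D^2$ deconfined lines. They are permuted by $Z\mapsto Z^\ell$, since $\mathsf G_\ell$ fixes $\mathsf S(\mathbf 1+b)$.

For deconfined $Z$, (4.1) gives $\alpha_Z\le d_Z=\alpha_Z(1+d)/(1+t_Z)$, so $-1<t_Z\le d$. The same inequalities hold for $1/t_Z$, which equals $t_{Z^\ell}$ when $\omega(\ell)=-1$. Hence

$$t_Z=\epsilon^{i}\quad\text{with}\quad|i|\le j\qquad(Z\text{ deconfined})\,. \tag{4.2}$$

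Finally, put

$$\lambda=(\mathsf Sv)_1=\frac{1-d}{D(1+d)}\,.$$

The integer $d+1/d$ is at least $3$, so $\lambda^2\ge1/(5D^2)$.

We now use Schopieray's conductor bound [9]. For a spherical fusion category $\mathcal A$ and a character $\omega$ of the Galois group of its dimension field, it states that $|\sum_\tau\omega(\tau)/\tau(\dim\mathcal A)|^2$ is at most the inverse of the conductor of $\omega$. Here it reads $\lambda^2\le1/\Delta$, so $\Delta\le5D^2$. Hua's estimate $\log\epsilon<\sqrt\Delta\,(1+\frac12\log\Delta)$ [16] then gives

$$\log\epsilon<\sqrt5\,D\,(2+\log D)\,. \tag{4.3}$$

It remains to bound the exponent $j$.

### 4.2 A large prime and its block

Suppose, for a contradiction, that $j>63D^6$.

The pair $(\epsilon^{1/2},\epsilon^{-1/2})$ is a Lehmer pair, and every Lehmer number of index greater than $30$ has a primitive prime divisor [17]. At index $2j$, this gives a prime $q\nmid\Delta$ such that $\epsilon$ has order exactly $2j$ modulo any prime $\mathfrak q$ above $q$. The order of a norm-one unit divides $q-1$ or $q+1$. Therefore

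$$q\ge 2j-1>125D^6\,,\qquad d\equiv-1\pmod{\mathfrak q}\,. \tag{4.4}$$

From now on, congruences of algebraic numbers are modulo $\mathfrak q$. Let $B$ be the block of the trivial line. It has four properties.

1. It contains $b$, because $\chi_b(X)=\alpha_X-\beta_X/d\equiv d_X$.
2. It is stable under $Z\mapsto Z^\ell$. By (3.2), $\chi_{Z^\ell}(X)=\chi_Z(\mathsf G_\ell^{-1}X)/\chi_Z(\mathsf G_\ell^{-1}\mathbf 1)$, and the denominator is the unit $1$ or $t_Z$. So for $Z\in B$, the line $Z^\ell$ lies in the block of $1^\ell\in\{1,b\}$.
3. For $Z\in B$ we have $1/\mathsf S_{1Z}\equiv0$, because $\mathsf S_{1Z}^{-2}=\sum_X\chi_Z(X)\chi_Z(X^*)\equiv D^2(1+d)^2$.
4. A deconfined $Z\in B$ has $t_Z=d^{\pm1}$. This follows from $t_Z\equiv d$, from (4.2), and from the order of $\epsilon$.

Define an integer vector $r$, supported on the deconfined lines of $B$, by $r_Z=\pm\alpha_Z$ when $t_Z=d^{\pm1}$. Using (4.1), we find

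$$P_B\,\mathsf Sv=\lambda r+w\,,\qquad w=2\sum_{Y\in B\ \mathrm{confined}}\mathsf S_{1Y}\,Y\,. \tag{4.5}$$

On the support of $r$, the dimension $d_Z$ is $\alpha_Z$ or $d\,\alpha_Z$, and in both cases $d_Z\equiv r_Z$. We set $L=\|r\|^2$, an integer with $2\le L\le2D^2$.

The twists on the support of $r$ have $q$-power order, by the block theorem. They form a set that is stable under $\theta\mapsto\theta^{\ell^2}$ and has at most $2D^2<(q-1)/2$ elements. They are therefore all trivial. Moreover, $\mathsf G_\ell\mathsf Sv=\omega(\ell)\mathsf Sv$, and $\mathsf G_\ell$ preserves the support of $r$. Hence

$$\mathsf Tr=r\,,\qquad \mathsf G_\ell\,r=\omega(\ell)\,r\,. \tag{4.6}$$

### 4.3 The crosscap modulo $\mathfrak q$

Since $q$ is odd, the Frobenius theorem shows that

$$V_1=\mathsf T_2^2\mathsf S_2\,\mathbf 1\,,\qquad V=\mathsf T_2^2\mathsf S_2\,r$$

are $\mathfrak q$-integral. We now compute their dimensions modulo $\mathfrak q$. Introduce the symmetric matrix

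$$\mathsf H=\mathsf S\,\mathsf T_2^2\mathsf S_2=(\mathsf S_2\mathsf T_2^2\mathsf S_2)\,\mathsf S_{2'}\,.$$

Choose $\ell$ with $2\ell\equiv1$ modulo $N_{2'}$ and $\ell\equiv1$ modulo $N_2$. The odd part of (3.2) gives $\mathsf S\mathsf T^2\mathsf S=\mathsf T_{2'}^{-\ell}\,\mathsf G_\ell\mathsf H\,\mathsf T_{2'}^{-\ell}$. Thus $(\mathsf S\mathsf T^2\mathsf S)_{11}$ is $\mathsf H_{11}$ or $\mathsf H_{b1}$. After division by $\mathsf S_{11}$, it is either $\chi_1(V_1)$ or $d\,\chi_b(V_1)\equiv-\chi_1(V_1)$.

On the other hand, [18, Theorem 4.1] gives $\nu_2(x)\dim\mathcal A=\sum_Z[Z:x]\,d_Z\theta_Z^2$, where $[Z:x]$ is the multiplicity of $x$ in the object underlying $Z$. Multiplying by $d_x$ and summing over all simple lines of $\mathcal A$ yields

$$\frac{(\mathsf S\mathsf T^2\mathsf S)_{11}}{\mathsf S_{11}}=\kappa_0+\kappa\,,\qquad \kappa_0=\sum_{a\in\mathcal A_0}\nu_2(a)d_a\,.$$

Here $\kappa_0$ is an integer with $|\kappa_0|\le D$. By the symmetry of $\mathsf H$,

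$$\chi_1(V)=\sum_Z r_Z\frac{\mathsf H_{Z1}}{\mathsf S_{11}}=\sum_Zr_Zd_Z\,\chi_Z(V_1)\equiv L\,\chi_1(V_1)\equiv\pm L(\kappa_0+\kappa)\,.$$

For each confined $Y\in B$, define

$$m_Y=\chi_Y\big((1-\mathsf S_q^{-1})V\big)=\chi_Y(V)-\frac{(\mathsf S_{q'}V)_Y}{\mathsf S_{1Y}}\,. \tag{4.7}$$

The last term vanishes modulo $\mathfrak q$, by the Frobenius theorem and property 3. Since $Y\in B$, we obtain

$$m_Y\equiv\pm L(\kappa_0+\kappa)\,. \tag{4.8}$$

In App. A we show that $m_Y$ is an ordinary integer.

### 4.4 A small value of $m_Y$

Let $\eta=\|(1-\mathsf S_q^{-1})r\|$. By (3.1) and (4.6), we also have $\eta=\|(\mathsf U_q-1)r\|$.

The vector $\mathsf Sv$ is fixed by $\mathsf U_q$, because $\mathsf Tv=v$. By the block theorem, so is $P_B\mathsf Sv$. Applying $\mathsf U_q-1$ to (4.5) gives

$$|\lambda|\,\eta=\|(\mathsf U_q-1)w\|\le2\|w\|\,. \tag{4.9}$$

The block must contain a confined line. Otherwise $w=0$, and (4.9) gives $\mathsf S_qr=r$. Then $\chi_1(r)=(\mathsf S_{q'}r)_1/\mathsf S_{11}\equiv0$. However, $\chi_1(r)=\sum_Zr_Zd_Z\equiv L$, and $0<L<q$.

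The numbers $m_Y\mathsf S_{1Y}$ are among the coordinates of the vector $\mathsf H(1-\mathsf S_q^{-1})r$, whose norm is $\eta$. Summing over confined $Y\in B$ and using (4.9), we find

$$\sum_Ym_Y^2\,\mathsf S_{1Y}^2\ \le\ \eta^2\ \le\ \frac{4\|w\|^2}{\lambda^2}\ =\ \frac{16}{\lambda^2}\sum_Y\mathsf S_{1Y}^2\,.$$

Hence some confined $Y\in B$ has $|m_Y|\le4/|\lambda|<9D$.

By (2.3) and (4.4), $\kappa^2=kd\equiv-k$. So (4.8) shows that $q$ divides the integer

$$(m_Y\mp L\kappa_0)^2+L^2k\,. \tag{4.10}$$

This integer is positive, because $\kappa\ne0$. It is at most $(9D+2D^3)^2+4D^6\le125D^6$, which contradicts (4.4).

Therefore $j\le63D^6$, and (4.3) bounds $\log d=j\log\epsilon$. There are finitely many fusion rings of bounded dimension, and each has finitely many categorifications by Ocneanu rigidity [19]. We have reached our main result:

**Finiteness theorem:** *Every two-sector category with $\kappa\ne0$ satisfies*

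$$\log d\le150\,D^7\,(2+\log D)\,.$$

*For each $D$, there are only finitely many such categories up to equivalence.*

## 5. Applications

### 5.1 Example: Abelian and Dijkgraaf–Witten theories

Let $\mathcal B$ have integer quantum dimensions, as do all Abelian TQFTs and all twisted or untwisted finite gauge theories. Ocneanu rigidity also leaves only finitely many braided functors $\mathcal B\to\mathcal Z(\mathcal A)$ for each $\mathcal A$ [19]. A bound on $d$ therefore leaves finitely many gaugings.

If $D=\dim\mathcal B$ is odd, then $\kappa\neq0$ by (2.3).

If $\mathcal B$ is Abelian, all twisted sector lines of $S$ have the same dimension, and their number is the number of fixed points of $S$. When this number is odd, an odd number of them are self-dual, so again $\kappa\neq0$. Combining these observations with Constraint 2.2 gives:

**Constraint 5.1:** *Let $\mathcal B$ be a unitary MTC with integer quantum dimensions, and let $S$ be an indecomposable surface. Then $S_1\boxplus S$ admits only finitely many choices of generalized symmetry fractionalization and discrete torsion in each of the following cases:*

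1. *$\dim\mathcal B$ is odd;*
2. *$S$ is non-invertible;*
3. *$\mathcal B$ is Abelian and $S$ has an odd number of fixed points.*

*For any $S$, only finitely many choices have $\kappa\neq0$.*

There are finitely many indecomposable surfaces. So in the first case, $\mathcal B$ has finitely many two-surface gaugings altogether.

### 5.2 Example: near-group fusion rules

Let $\mathcal A$ be any fusion category over $\mathbb C$ with the rules (1.1). We assume neither unitarity nor a braiding on its invertible lines.

If the roots of $z^2-mz-|G|$ are rational, the positive root divides $|G|$ and exceeds $m$, so $m<|G|$.

Suppose the roots are irrational. Near-group categories are spherical [20]. A dimension function is non-zero on $\rho$, so it is trivial on $G$ and sends $\rho$ to one of the roots. Some Galois conjugate of $\mathcal A$ is therefore pseudo-unitary, with the same fusion rules. It is a two-sector category with $D=|G|$ and $\kappa=\pm d_\rho\neq0$. Since $m<d_\rho=\sqrt{Dd}\le\max(D,d)$, we conclude:

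**Constraint 5.2:** *For every finite group $G$, the fusion rules $G+m$ are realized over $\mathbb C$ for only finitely many $m$. Each such $m\ge1$ satisfies $\log m\le150\,|G|^7(2+\log|G|)$.*

The known families with $m=|G|$ [3] illustrate the mechanism of Sec. 4. For them, $(d_\rho+2)^2=(|G|+4)(d_\rho+1)$. At primes dividing $|G|+4$, the dimension $d_\rho$ is thus congruent to the small integer $-2$. Correspondingly, $|G|+4=2^2+k$ has the shape (4.10).

### 5.3 Example: other fusion rules

Consider the pseudo-unitary fusion categories whose invertible lines form a fixed group $G$ of odd order that acts transitively on the remaining lines. They are two-sector categories with $D$ odd, so there are finitely many of them. This includes the Haagerup–Izumi rules with multiplicity studied in [8], $\rho\otimes\rho\cong1\oplus m\bigoplus_g g\rho$, with any associator on $G$.

Next suppose that $\mathcal A$ has a fusion subcategory $\mathcal A_0$ containing all simple lines except one, $\rho$. Then $a\otimes\rho\cong d_a\cdot\rho$, so $\mathcal A_0$ has integer dimensions. Also $\rho$ is self-dual, so $\kappa\ne0$. There are finitely many integral fusion categories of each rank [19], and we obtain a case of rank finiteness:

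**Claim 5.3:** *In each rank, only finitely many pseudo-unitary fusion categories have a fusion subcategory of rank one less.*

## 6. Discussion and Conclusion

We have shown that generalized symmetry fractionalization is finite for a large class of two-surface algebras, without assuming rank finiteness. Several questions remain open.

- For integral $\mathcal B$, the one two-surface case we have not treated has $\dim\mathcal B$ even, $S$ invertible and $\kappa=0$. Two-sector categories with $\kappa=0$ do exist, for example the even-order Haagerup–Izumi categories of [8]. For them the integer (4.10) may vanish.
- Our bound is exponential in a power of $D$, and we expect it to be far from optimal. A version of (4.8) modulo powers of $\mathfrak q$ might improve it considerably.
- With more surfaces, or with non-integer anyon dimensions, $m_Y$ need not be rational. The theorems of Sec. 3 still apply, but one would have to control all Galois conjugates of $m_Y$ at once.

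## Appendix A. Integrality of $m_Y$

Let $Y\in B$ be confined. By (4.7),

$$\mathsf S_{1Y}\,m_Y=(\mathsf Hr)_Y-(\mathsf H\mathsf S_q^{-1}r)_Y\,. \tag{A.1}$$

We show first that $m_Y$ is rational, and then that it is integral at every prime.

**Rationality.** Represent $\ell\in(\mathbb Z/N)^\times$ by an odd integer. The matrix $\mathsf S\mathsf T^2\mathsf S$ is the image of $\left(\begin{smallmatrix}-1&0\\2&-1\end{smallmatrix}\right)$. Direct multiplication modulo $N$ gives

$$\begin{pmatrix}-1&0\\2\bar\ell&-1\end{pmatrix}=\begin{pmatrix}1&\frac{1-\ell}2\\0&1\end{pmatrix}\begin{pmatrix}-1&0\\2&-1\end{pmatrix}\begin{pmatrix}\bar\ell&0\\0&\ell\end{pmatrix}\begin{pmatrix}1&\frac{\ell(\ell-1)}2\\0&1\end{pmatrix}.$$

We use this identity in $\Gamma_2$, and (3.2) in $\Gamma_{2'}$. By (M2),

$$\sigma_\ell(\mathsf H)=\mathsf T_2^{(1-\ell)/2}\,\mathsf H\,\mathsf G_\ell^{-1}\,\mathsf T_2^{\ell(\ell-1)/2}\,.$$

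The twist of $Y$ has $q$-power order, so $\mathsf T_2$ acts trivially on $Y$. Together with (4.6), this shows that $\sigma_\ell$ multiplies $(\mathsf Hr)_Y$ by $\omega(\ell)$.

The matrix $\mathsf H\mathsf S_q^{-1}$ lies in $\varrho(\Gamma_{q'})$, so its image under $\sigma_\ell$ depends only on $\ell$ modulo $N_{q'}$. So does $\omega(\ell)$, because $q\nmid\Delta$. For the second term of (A.1), we may therefore take $\ell\equiv1$ modulo $N_q$. Then $\sigma_\ell$ fixes $\mathsf S_q$, and $\mathsf G_\ell$ commutes with it. The same computation shows that this term is also multiplied by $\omega(\ell)$.

Finally, $\sigma_\ell(\mathsf S_{1Y})=\omega(\ell)\mathsf S_{1Y}$, because $t_Y=-1$. Hence $m_Y\in\mathbb Q$.

**Odd primes.** Integrality at $q$ was shown in deriving (4.8). At any other odd prime, the vector $(1-\mathsf S_q^{-1})V$ is integral by the Frobenius theorem, and hence so is $m_Y$.

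**The prime 2.** We have $\mathsf H=\mathsf U_2^2\,\mathsf S_2^2\,\mathsf S_{2'}$. The factor $\mathsf S_2^2$ is a signed permutation matrix by (M2), and $\mathsf S_{2'}(1-\mathsf S_q^{-1})r$ is integral above $2$ by the Frobenius theorem. Since $\mathsf U_2$ is symmetric, it suffices to show that $(\mathsf U_2^2)_{XY}/\mathsf S_{1Y}$ is integral above $2$ for every $X$.

The element $\Omega=\sum_X\overline{\chi_Y(X)}\,X$ has algebraic integer coefficients, and $\chi_Z(\Omega)=\delta_{ZY}/\mathsf S_{1Y}^2$. By (M3), $\mathsf U^2\Lambda_\Omega\mathsf U^{-2}$ has algebraic integer entries. Conjugating by $\mathsf U_{2'}^{-2}$ and using the Frobenius theorem, we see that $\mathsf U_2^2\Lambda_\Omega\mathsf U_2^{-2}$ is integral above $2$. Its diagonal entries are

$$|(\mathsf U_2^2)_{XY}|^2/\mathsf S_{1Y}^2\,.$$

The number $(\mathsf U_2^2)_{XY}$ lies in $\mathbb Q(\zeta_{N_2})$, which has a unique prime above $2$. It therefore has the same valuation as its complex conjugate. So $(\mathsf U_2^2)_{XY}/\mathsf S_{1Y}$ is integral above $2$, and $m_Y\in\mathbb Z$.
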